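\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{microtype}

\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Semi-Algebraic Range Searching at the Cost of\\ Simplex Range Searching, for Inputs of Bounded Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study range searching amid $n$ points in $\reals^d$, with semi-algebraic ranges of constant
complexity, when the coordinates of the points and the coefficients of the ranges are rational
numbers of $O(\log n)$ bits. We show that, for any storage parameter $n\le s\le n^{2d/(d+1)}$, a
query can be answered in $O^*(n/s^{1/d})$ time, using $O^*(s)$ storage and expected preprocessing
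(the $O^*(\cdot)$ notation hides factors $n^\eps$). This is the bound known for simplices. It holds in
every dimension, whatever the degree of the ranges and their number of degrees of freedom.

In particular, $n$ queries on $n$ points take $O^*(n^{2d/(d+1)})$ time altogether. For $d\ge3$, the
best previous exponent grows with the number of degrees of freedom of the ranges, and tends to $2-1/d$.
For general ranges we thus replace $5/3$ by $3/2$ in three dimensions, and $7/4$ by $8/5$ in four.
We also improve the known tradeoff for larger storage. Our applications include intersection
searching and continuous collision detection amid objects of arbitrary shape, and an incidence bound
for points and hypersurfaces of polynomially bounded height.

The data structure is derived, by compactness and linear programming duality, from a theorem on
measures supported on an incidence variety. Its proof combines polynomial partitioning in the space
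of tangent elements with a comparison of the point distribution at two scales, $\rho$ and $\rho^2$.
\end{abstract}

%-------------------------------------------
\section{Introduction}

In \emph{semi-algebraic range searching} we preprocess a set $P$ of $n$ points in $\reals^d$ so as to
detect, count, or report the points of $P$ in a query range, which is defined by a constant number of
polynomial inequalities of constant degree. Intersection searching reduces to this problem, by viewing
each input object as a point in its parametric space.

For simplices, a query can be answered in roughly $n/s^{1/d}$ time with $s$ storage~\cite{Mat}, and this
is nearly optimal in the semigroup model~\cite{Ch89}. In their study of intersection searching amid
tetrahedra in $\reals^4$, Ezra and Sharir~\cite{ES} combined the polynomial partitioning structures
of~\cite{AAEZ,AMS,MP} to obtain the same bound for semi-algebraic ranges that have only $d$ degrees of
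freedom. Most ranges have more. For ranges with $t$ degrees of freedom, the same primal-dual
technique gives query time about
\begin{equation}\label{eq:old}
\bigl(n/s^{1/t}\bigr)^{\frac{1-1/d}{1-1/t}} ;
\end{equation}
see Agarwal et al.~\cite{AAEKS}. The cost of $n$ queries is then about $n^{(2dt-d-t)/(dt-1)}$, which
tends to $n^{2-1/d}$ as $t$ grows, against $n^{2d/(d+1)}$ for simplices.

Agarwal, Ezra and Sharir~\cite{AES} ask whether this gap can be narrowed. They, and independently Chan,
Cheng and Zheng~\cite{CCZ}, narrow it in the plane, to $n^{(7t-6)/(5t-4)}$ against $n^{4/3}$, by cutting
curves into pseudo-segments~\cite{SZ}. Chan and Zheng~\cite{CZ} have recently improved the cutting bound
for circles and parabolas. Afshani and Cheng~\cite{AC22} improve the tradeoff for random points.
We are not aware of a general worst-case improvement of~(\ref{eq:old}) in any dimension $d\ge 3$,
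even for integer inputs. In this paper we close the gap, in all dimensions, for inputs of bounded
precision and for up to $n$ queries.

%---------------------------------------------------------
\paragraph{The setup.}
Fix integers $d\ge2$, $b$ and $\Delta$. A \emph{range} is a subset of $\reals^d$ given by a Boolean
combination of sign conditions on $b$ polynomials of degree at most $\Delta$. We assume that the
coordinates of the points and the coefficients of these polynomials are rational numbers of
\emph{height} at most $B$, that is, with numerator and denominator at most $B$ in absolute value.
The $O^*(\cdot)$ notation hides a factor $(nB)^\eps$, for any $\eps>0$, and a coefficient that depends on
$\eps,d,b,\Delta$. For $O(\log n)$-bit numbers this is its usual meaning. We make no assumption of
general position. Query bounds apply to detection, counting and semigroup queries; reporting takes
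additional time linear in the output size. Throughout the paper we put
\[
\alpha_0=\frac{2d}{d+1}.
\]

%---------------------------------------------------------
\paragraph{Range queries.}
Our main result is the following.
%---------------------------------
\begin{theorem}\label{thm:main}
A set of $n$ points of height at most $B$ in $\reals^d$ can be preprocessed, deterministically, in
$O^*(n^{2d/(d+1)})$ time and storage, so that a query with any range of height at most $B$ takes
$O^*(n^{(d-1)/(d+1)})$ time.
\end{theorem}
%---------------------------------
These bounds lie on the tradeoff curve for simplices. Interpolating with the known structures, in the real RAM
model in which those are stated, we obtain:
%---------------------------------
\begin{theorem}\label{thm:tradeoff}
(i) For any $n\le s\le n^{\alpha_0}$, a query can be answered in $O^*(n/s^{1/d})$ time, with $O^*(s)$
storage and expected preprocessing.

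(ii) Suppose that the coefficients of the ranges are fixed rational polynomials in $t>d$ parameters, each of
height at most $B$. For any $n^{\alpha_0}\le s\le n^t$, a query can be answered in
$O^*\bigl((n^t/s)^{(\alpha_0-1)/(t-\alpha_0)}\bigr)$ time, with $O^*(s)$ storage and expected preprocessing.
\end{theorem}
%---------------------------------
When $t>d$ this improves~(\ref{eq:old}) for every $n<s<n^t$. One should not expect the bound in (i) to
persist beyond $s=n^{\alpha_0}$. For example, annulus reporting in the plane with query time $Q$ needs
$n^{3-o(1)}/Q^5$ storage on a pointer machine~\cite{AC21}, and $n^3/Q^5$ exceeds $n^2/Q^2$ exactly when $Q<n^{1/3}$.

%---------------------------------------------------------
\paragraph{The batched problem.}
A \emph{biclique partition} of a bipartite graph is a partition of its edges into complete bipartite
graphs. Its \emph{size} is the total size of their vertex sets.
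%---------------------------------
\begin{corollary}\label{cor:batch}
Given $n$ points and $m\le n$ ranges in $\reals^d$, all of height at most $B$, one can count the points in each
range, and compute a biclique partition of the containment graph, in expected time and size
\[
O^*\bigl((mn)^{d/(d+1)}+n\bigr).
\]
If this graph contains no $K_{h,h}$, then it has $O^*\bigl(h((mn)^{d/(d+1)}+n)\bigr)$ edges.
\end{corollary}
%---------------------------------
In particular, $n$ points and $n$ bounded-degree hypersurfaces of polynomially bounded height, with no
$K_{h,h}$ for a fixed $h$, have $O(n^{2d/(d+1)+\eps})$ incidences. The general Zarankiewicz-type bounds
of~\cite{FPSSZ,TY} allow arbitrary real inputs, but reach this exponent only when the hypersurfaces have at
most $d$ degrees of freedom.

%---------------------------------------------------------
\paragraph{Intersection searching.}
By Corollary~\ref{cor:batch}, the cost of a batched intersection problem with $n$ objects of each of two kinds
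can be bounded in terms of the \emph{simpler} kind alone. For example, we show in Section~\ref{sec:app} that, for inputs of
bounded precision, the intersecting pairs among $n$ lines and $n$ arbitrary semi-algebraic objects of constant complexity
can be counted in $O^*(n^{8/5})$ time in $\reals^3$ and in $O^*(n^{12/7})$ time in $\reals^4$. The latter is the bound
that the primal-dual technique of~\cite{ES} gives for tetrahedra. The same bound holds for detecting a collision
between $n$ linearly moving translates of a body and $n$ obstacles of arbitrary shape and algebraic motion.

We stress that the bound on the precision is used in the proof. We do not prove Theorem~\ref{thm:main} for arbitrary
real inputs.

%---------------------------------------------------------
\paragraph{Sources of the technique.}
As in~\cite{ES}, we localize the problem until the objects can be replaced by hyperplanes. Here the replacement is only
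approximate: over a cube of side $\rho$, a smooth hypersurface stays within $O(\rho^2)$ of a hyperplane. Such
$\rho\times\rho^2$ boxes are a standard tool in harmonic analysis; see, e.g., Wolff~\cite{Wolff}. We also use polynomial
partitioning~\cite{GK}, the lifting of a curve to its tangent elements from~\cite{ESZ,SZ}, and the classical idea
of bounding the number of cells by counting the vertices in them (see, e.g.,~\cite{Ch93}). The new ingredients are the reduction
to a statement about a single limit measure, and the dichotomy that proves this statement.

The paper is organized as follows. Section~\ref{sec:ds} derives Theorem~\ref{thm:main} from a theorem on measures,
which is proved in Section~\ref{sec:rect}. Section~\ref{sec:trade} gives the tradeoff and the batched bounds, and
Section~\ref{sec:app} presents the applications.

%-------------------------------------------
\section{Range Searching with $O^*(n^{2d/(d+1)})$ Storage}
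\label{sec:ds}

We first treat a query that consists of one polynomial $g$, and compute its sign at all the input points. Put
$D=\binom{d+\Delta}{d}$. Replace each point $p$ by the vector $u\in\reals^D$ of its monomials of degree at most $\Delta$, and
$g$ by its coefficient vector $v$, so that $g(p)=\ip uv$. There are numbers $\delta_{\min}=B^{-O(1)}$ and $\delta_{\max}=B^{O(1)}$
such that, for all points and queries,
\begin{equation}\label{eq:gap}
\ip uv=0\qquad\text{or}\qquad \delta_{\min}\le|\ip uv|\le\delta_{\max}.
\end{equation}
Fix $\alpha>\alpha_0$ and $\eta>0$; at the end we let them tend to $\alpha_0$ and to $0$. Let $I=[-2^D,2^D]^D$. For nonempty
$U,V\subseteq I$ we call $U\times V$ a \emph{rectangle}, and put
\[
\delta(U,V)=\sup\{|\ip uv| : u\in U,\ v\in V\}.
\]
All the geometry that we need is contained in the following theorem.
%---------------------------------
\begin{theorem}\label{thm:rect}
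Let $X\subseteq\reals^D$ be a real algebraic set of dimension at most $d$. Let $\pi$ be a Borel probability measure on
$\{(u,v)\in I\times I : u\in X,\ \ip uv=0\}$, and let $\mu,\nu$ be finite Borel measures on $I$. Then for every $C>0$ there are
compact sets $U,V\subseteq I$ such that
\[
\pi(U\times V)>C\,\bigl(\mu(U)+\nu(V)\bigr)^{\alpha}\,\delta(U,V)^{\eta}.
\]
\end{theorem}
%---------------------------------

%--------------------------------------
\paragraph{A sketch of the analysis.}
A \emph{subproblem} is a pair $(S,\delta)$, where $S$ is a nonempty set of lifted input points and $\delta>0$. A query $v$ is
\emph{valid} for it if $|\ip uv|\le\delta$ for all $u\in S$. We normalize a subproblem by a linear map, and round points and queries
to a grid of constant size. This determines the sign of $\ip uv$, except for pairs of grid cells on which the inner product can
vanish. We cover these pairs by rectangles, and recurse in each rectangle. Theorem~\ref{thm:rect} is the dual form of the
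statement that some such cover decreases the potential $|S|^\alpha\delta^\eta$. A branch ends when $\delta<\delta_{\min}$.

%--------------------------------------------
\subsection{A fractional cover on a grid}

For an integer $M$, partition $I$ into grid cells of side $2^{-M}$. A \emph{block} is a nonempty union of cells. Call a finite
nonempty set $S\subset I$ \emph{admissible} if it lies in the image of a polynomial map $\reals^d\to\reals^D$ of degree at most
$\Delta$, and let $\mu_S$ be the uniform distribution on $S$. A pair of cells $(c,c')$ is \emph{mixed} if $c$ contains a point of
$S$ and $\ip uv$ vanishes somewhere on the product of the closures of $c$ and $c'$.

%---------------------------------
\begin{lemma}\label{lem:compact}
There is a constant $M$ with the following property. Let $S$ be admissible, let $\nu$ be a measure of total mass at most $2$ on the
cells, and let $\pi$ be a probability distribution on the mixed pairs. Then there are blocks $U,V$ with
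\[
\pi(U\times V)>2\bigl(\mu_S(U)+\nu(V)\bigr)^\alpha\delta(U,V)^\eta .
\]
\end{lemma}
%---------------------------------
\begin{proof}
Suppose that each $M$ has a counterexample $(S_M,\nu_M,\pi_M)$. Place the masses of $\nu_M$ and $\pi_M$ at the centers of the cells,
and pass to a subsequence along which $\mu_{S_M},\nu_M,\pi_M$ converge weakly, to $\mu,\nu,\pi$. Clearly $\ip uv=0$ on the support of $\pi$.

By a dimension count, any $d+1$ polynomials of degree at most $\Delta$ in $d$ variables satisfy a nontrivial polynomial relation,
of degree bounded in terms of $d$ and $\Delta$. Hence, for each set of $d+1$ coordinates of $\reals^D$, some polynomial of bounded degree
in these coordinates, with coefficient vector of norm $1$, vanishes on $S_M$. Along a further subsequence these polynomials converge to
nonzero polynomials. Their common zero set $X$ has dimension at most $d$, since none of its projections onto $d+1$ coordinates has an
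interior point. The first cell of a mixed pair meets $S_M$, so $u\in X$ on the support of $\pi$.

Theorem~\ref{thm:rect}, with $C=2$, yields compact sets $U,V$. For a sufficiently small $\rho>0$, its strict inequality
still holds when $U$ and $V$ are replaced, on the right-hand side only, by their closed $2\rho$-neighborhoods $U^+,V^+$ in $I$. Let $U_M,V_M$ be the unions of the
cells that meet the open $\rho$-neighborhoods of $U,V$. For large $M$ they lie in $U^+,V^+$. Weak convergence gives
\begin{gather*}
\liminf\pi_M(U_M\times V_M)\ge\pi(U\times V),\\
\limsup\mu_{S_M}(U_M)\le\mu(U^+),\qquad \limsup\nu_M(V_M)\le\nu(V^+).
\end{gather*}
So $U_M,V_M$ satisfy the inequality of the lemma for large $M$, a contradiction.
\end{proof}

Fix this $M$. For a product of blocks $R=U_R\times V_R$ put
\[
\omega(R)=\mu_S(U_R)^{\alpha-1}\,\delta(U_R,V_R)^\eta .
\]
%---------------------------------
\begin{lemma}\label{lem:frac}
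For every admissible $S$ there are weights $x_R\ge0$, on the products of blocks with $\omega(R)\le1/2$, such that each mixed pair is
covered with total weight at least $1$, and, for every cell $c'$,
\[
\sum_R x_R\,\omega(R)\,\mu_S(U_R)+\sum_{R:\;c'\subseteq V_R}x_R\,\omega(R)\le\frac12 .
\]
\end{lemma}
%---------------------------------
\begin{proof}
Consider the linear program that minimizes the largest left-hand side, subject to the covering constraints. Its dual maximizes the total
mass of a measure $y$ on the mixed pairs, subject to
\[
y(R)\le\omega(R)\bigl(\mu_S(U_R)+\nu(V_R)\bigr)\qquad\text{whenever }\omega(R)\le1/2,
\]
where $\nu$ ranges over the probability distributions on the cells. Suppose that a feasible $y$ has mass greater than $1/2$. Normalize it to a
distribution $\pi$, and let $\pi_2$ be the second marginal of $\pi$. Lemma~\ref{lem:compact}, applied to $\nu+\pi_2$, gives $R$ with
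\[
\pi(R)>2\,\omega(R)\bigl(\mu_S(U_R)+\nu(V_R)+\pi_2(V_R)\bigr).
\]
Since $\pi(R)\le\pi_2(V_R)$, we have $\omega(R)<1/2$. Since $\pi(R)\le2y(R)$, the dual constraint of $R$ is violated. Thus the dual optimum
is at most $1/2$, and the lemma follows by duality.
\end{proof}

%--------------------------------------------
\subsection{One step of the recursion}

\paragraph{Normalizing a subproblem.}
Given $(S,\delta)$, choose a basis $u_1,u_2,\ldots$ of the span of $S$ greedily, each time taking the point of $S$ farthest from the span of the
previous ones. In the associated (unnormalized) Gram--Schmidt basis, every point of $S$ has coefficients in $[-1,1]$. By back substitution,
the coefficient vector $u'$ of any $u\in S$ in the basis $(u_i)$, padded with zeros, lies in $I$. Map a valid query $v$ to
$v'=(\ip{u_i}v/\delta)_i\in I$, padded in the same way. Then
\[
\ip{u'}{v'}=\ip uv/\delta\qquad\text{for all }u\in S.
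\]
Both maps extend to linear maps of $\reals^D$. In particular, the image of $S$ is admissible.

Rounding the weights of Lemma~\ref{lem:frac} directly would lose a factor that depends on $M$. We therefore compose many steps before applying
randomized rounding.
%---------------------------------
\begin{lemma}\label{lem:step}
Given a subproblem $(S,\delta)$, one can compute in $O(|S|)$ time the following objects: two arrangements of $O(1)$ hyperplanes in $\reals^D$,
whose faces divide the points and the valid queries into \emph{types}; and $O(1)$ subproblems $(S_\tau,\delta_\tau)$, each with a set $V_\tau$
of queries valid for it. The sets $S_\tau\subseteq S$ and $V_\tau$ are unions of types, and:
\begin{itemize}
\item[(a)] for each point type and query type, either the sign of $\ip uv$ on their product is constant and known, or the product is contained
in some $S_\tau\times V_\tau$;
\item[(b)] $\sum_\tau|S_\tau|^\alpha\delta_\tau^\eta\le\frac12|S|^\alpha\delta^\eta$;
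\item[(c)] $\sum_{\tau:\,v\in V_\tau}|S_\tau|^{\alpha-1}\delta_\tau^\eta\le\frac12|S|^{\alpha-1}\delta^\eta$ for every valid query $v$.
\end{itemize}
\end{lemma}
%---------------------------------
\begin{proof}
Normalize the subproblem. Each product of blocks $R$, such that $U_R$ contains the image of a point, defines a child. Its points are the
$u\in S$ with $u'\in U_R$, its bound is $\delta\cdot\delta(U_R,V_R)$, and it receives the queries with $v'\in V_R$, which are valid for it.
Repeat this for $L$ levels, where $L$ is a constant fixed below. This auxiliary tree has $2^{O(L)}$ nodes; here and below the implied constants
do not depend on $L$. Pull back the grid hyperplanes of all the nodes, and let the types be the faces of the two resulting arrangements.
There are $2^{O(L)}$ types.

Call a point $u$ and a query $v$ \emph{decided} if they both reach some node of depth less than $L$ at which their cells are not mixed.
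This property, and the sign of $\ip uv$ when it holds, depend only on the two types.

Apply Lemma~\ref{lem:frac} at each node. For a node $\tau$ of depth $L$, let $x_\tau$ be the product of the weights along its path, let $V_\tau$
be the set of queries that reach it, and put
\[
\omega_\tau=(|S_\tau|/|S|)^{\alpha-1}(\delta_\tau/\delta)^\eta .
\]
This is the product of the values $\omega(R)$ along the path, so $\omega_\tau\le2^{-L}$ whenever $x_\tau>0$. By induction on the depth,
every undecided pair is covered by the nodes $\tau$ with total weight at least $1$, and, for each $v$,
\begin{equation}\label{eq:sums}
\sum_\tau x_\tau\,\omega_\tau\,|S_\tau|/|S|\le2^{-L},\qquad \sum_{\tau:\,v\in V_\tau}x_\tau\,\omega_\tau\le2^{-L}.
\end{equation}

Select each $\tau$ independently with probability $\min\{1,\Lambda x_\tau\}$. An undecided pair of types remains uncovered with probability at most
$e^{-\Lambda}$. Consider one of the sums in~(\ref{eq:sums}), with $x_\tau$ replaced by the indicator that $\tau$ is selected. By Chernoff's bound, it exceeds
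$3\Lambda2^{-L}$ with probability at most $e^{-\Lambda}$. There are $2^{O(L)}$ bad events, so for a suitable $\Lambda=O(L)$ some selection avoids them all.
Choose $L$ so that $3\Lambda2^{-L}\le1/4$. Such a selection satisfies (a)--(c) with room to spare.

The auxiliary tree is built in $O(|S|)$ time. It has constant size, so a selection that satisfies (a)--(c) can be found by exhaustive search,
evaluating the sums to constant relative precision.
\end{proof}

%--------------------------------------------
\subsection{The data structure}

Start with all the points and with the bound $\delta_{\max}$, and apply Lemma~\ref{lem:step} recursively. A node is a leaf when its bound is smaller than
$\delta_{\min}$. By~(\ref{eq:gap}), a query that reaches a leaf vanishes at all its points.

At each internal node we have $|S|^\alpha\le|S|^\alpha(\delta/\delta_{\min})^\eta$, and by (b) the sum of the right-hand sides at least halves from one level to the next.
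Hence the depth is $O(\log(nB))$. Use (c) in the same way, and charge each leaf to its parent. We get, for every query $v$,
\begin{equation}\label{eq:tree}
\sum_{\text{all nodes}}|S|^\alpha=O\bigl(n^\alpha B^{O(\eta)}\bigr),\qquad
\sum_{\text{nodes reached by }v}|S|^{\alpha-1}=O\bigl(n^{\alpha-1}B^{O(\eta)}\bigr).
\end{equation}

\paragraph{Answering a query.}
The children of a node may overlap, so we have to avoid counting a point twice. At each node, assign every pair of types whose sign is not known
to exactly one child that covers it. Divide the points of a node into \emph{classes}, according to their types at that node (if it is internal) and at all its
ancestors. The classes are determined by $O(\log(nB))$ hyperplanes in $\reals^D$, so a node has $O(\log^D(nB))$ classes. These are our canonical sets.

A query descends with a list of live classes, starting with all the classes of the root. A live class whose sign is known at the current node is output
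with that sign. For any other live class, the query proceeds to the assigned child, where the subclasses of that class become live.
The output is thus a partition of $P$ into canonical sets, on each of which $g$ has a known sign. The time spent at a node is polylogarithmic in $nB$.

\paragraph{Ranges defined by several polynomials.}
We use a multi-level structure, by induction on $b$. To each canonical set $A$ we attach a structure for the remaining $b-1$ polynomials. It has
$O^*(|A|^{\alpha_0})$ size and preprocessing time, and $O^*(|A|^{\alpha_0-1})$ query time. By~(\ref{eq:tree}), and the bound on the number of classes, the totals are
$O^*(n^\alpha B^{O(\eta)})$ and $O^*(n^{\alpha-1}B^{O(\eta)})$. The last level returns a partition of $P$ into canonical sets on which all $b$ signs are known, and we keep
those that lie in the range. Since $\alpha-\alpha_0$ and $\eta$ are arbitrarily small, this proves Theorem~\ref{thm:main}, given Theorem~\ref{thm:rect}. $\Box$

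\medskip
\noindent{\bf Remarks. (i)} The algorithm uses only arithmetic on rationals of $O(\log(nB))$ bits, and never constructs a partitioning polynomial. Our proof gives no
explicit bound on $M$. The algorithm need not know $M$ and $L$, since it can try increasing values until the search in Lemma~\ref{lem:step} succeeds.

\medskip
\noindent{\bf (ii)} Rationality matters only through~(\ref{eq:gap}). On a real RAM, the theorem holds for all real points and queries that satisfy~(\ref{eq:gap}), with
$B=\delta_{\max}/\delta_{\min}$.

%-------------------------------------------
\section{Heavy Rectangles: Proof of Theorem~\ref{thm:rect}}
\label{sec:rect}

Suppose that the theorem fails. By inner regularity, there is then a constant $C$ such that
\begin{equation}\label{eq:F}
\pi(U\times V)\le C\bigl(\mu(U)+\nu(V)\bigr)^\alpha\delta(U,V)^\eta
\qquad\text{for all nonempty Borel sets }U,V\subseteq I.
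\end{equation}
We regard $(u,v)$ as a random pair with law $\pi$. Conditioning $\pi$ on an event of positive probability preserves~(\ref{eq:F}), with another constant.
We do so finitely many times, and $\pi$ always denotes the current measure. In this section constants may depend on $\pi$.

%--------------------------------------
\paragraph{A sketch of the analysis.}
We reach a contradiction by covering a fixed portion of $\pi$ with few small rectangles. We first reduce to points that lie on graphs of smooth functions, and then
examine the slopes of the graphs through a typical point. If these slopes lie in a hyperplane, then a point meets unusually few cells of a polynomial partition of the
space of tangent elements, and that partition supplies the rectangles. Otherwise the graphs meet transversally, and so only a few of them can be responsible for the
incidences in a small cube. We apply this fact in cubes of sides $\rho$ and $\rho^2$, and between these two scales we treat the graphs as hyperplanes.

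%--------------------------------------------
\subsection{Two consequences of the assumption}

Let $\lambda$ and $\lambda'$ be the laws of $u$ and $v$. They have no atoms: if $u_0$ were an atom of $\lambda$, the rectangle $\{u_0\}\times(u_0^\perp\cap I)$ would have
positive measure and $\delta=0$, and similarly for $\lambda'$.

%---------------------------------
\begin{lemma}\label{lem:marg}
There are an event $E_0$ of probability at least $3/4$ and a constant $C_0$ such that, for all Borel sets $U,V$,
\[
\pi\bigl(E_0\cap(U\times V)\bigr)\le C_0\bigl(\lambda(U)+\lambda'(V)\bigr)^\alpha .
\]
\end{lemma}
%---------------------------------
\begin{proof}
By the Lebesgue decomposition of $\mu$ with respect to $\lambda$, there is a set $U_0$ with $\lambda(U_0)\ge7/8$ on which $\mu$ is at most a constant multiple of $\lambda$.
Choose $V_0$ similarly for $\nu$ and $\lambda'$. Put $E_0=U_0\times V_0$, and apply~(\ref{eq:F}) to $(U\cap U_0)\times(V\cap V_0)$, noting that $\delta$ is bounded.
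\end{proof}

We use polynomial partitioning in the following standard form. Let a probability measure on $\reals^e$ vanish on all algebraic hypersurfaces, and let $k\ge1$.
Then there is a nonzero polynomial of degree $O(k)$ such that each connected component of the complement of its zero set, called a \emph{cell}, has measure at most $k^{-e}$
(Guth and Katz~\cite{GK}, by repeated use of the polynomial ham-sandwich theorem). There are $O(k^e)$ cells, and a semi-algebraic set of dimension $j$ and bounded complexity meets
$O(k^j)$ of them~\cite{BB,ST}.

%---------------------------------
\begin{lemma}\label{lem:two}
The following situation is impossible. A Borel map $\varphi(u,v)\in\reals^e$ has a law that vanishes on all algebraic hypersurfaces, and almost surely
$\varphi(u,v)\in\Gamma_u\cap\Gamma'_v$. Here $\Gamma_u$ and $\Gamma'_v$ are semi-algebraic sets of bounded complexity, whose descriptions are Borel functions of $u$ and of $v$,
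respectively, and whose dimensions are at most $i$ and $j$, where
\[
0\le i\le j\le d-1\qquad\text{and}\qquad e\ge i+j+2 .
\]
\end{lemma}
%---------------------------------
\begin{proof}
Partition the law of $\varphi$ with a large integer parameter $k$. For a cell $G$, let $U_G$ be the set of $u$ for which $\Gamma_u$ meets $G$, and define $V_G$ similarly. Then
$\sum_G\lambda(U_G)=O(k^i)$ and $\sum_G\lambda'(V_G)=O(k^j)$. Hence all but $k^e/4$ of the cells satisfy
\[
\lambda(U_G)=O(k^{i-e}),\qquad \lambda'(V_G)=O(k^{j-e}).
\]
The rectangles $U_G\times V_G$ of these cells cover probability at least $3/4$. Split each $V_G$ into $k^{j-i}$ parts of equal measure. We obtain $O(k^{e+j-i})$ rectangles,
both of whose sides have measure $O(k^{i-e})$. Lemma~\ref{lem:marg} gives $1/2\le O\bigl(k^{e+j-i-\alpha(e-i)}\bigr)$. This fails for large $k$, because
\[
\frac{e+j-i}{e-i}=1+\frac j{e-i}\le1+\frac j{j+2}\le1+\frac{d-1}{d+1}=\alpha_0<\alpha.\qedhere
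\]
\end{proof}

%--------------------------------------------
\subsection{Reduction to graphs of functions}

We use standard facts on Nash (that is, analytic and semi-algebraic) manifolds and maps; see~\cite{BCR}. Among the semi-algebraic subsets of
$\{(u,v): u\in X,\ \ip uv=0\}$ of positive measure, choose one, $\Sigma$, of the smallest dimension, and condition on it. Semi-algebraic sets of smaller dimension now have measure zero.

Outside such a set, $\Sigma$ is a Nash manifold, and any finitely many given semi-algebraic maps on $\Sigma$ are Nash and have locally constant rank. We may therefore pick a point of the
support of $\pi$ near which all this holds, and condition on a small neighborhood of it. We call this step \emph{localizing}. After localizing, each of the given maps is a submersion onto a
Nash manifold, and its law vanishes on the semi-algebraic subsets of smaller dimension of that manifold.

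%---------------------------------
\begin{lemma}\label{lem:graphs}
After further conditioning, there are an integer $1\le r\le d$, a semi-algebraic function $q=(x,z)\in\reals^{r-1}\times\reals$ of $u$, and a Nash coordinate $a$ for $v$, such that almost surely
\[
z=f_a(x).
\]
Here $(x,a)$ lies in a bounded open box, and $f$ is a Nash function on a neighborhood of its closure, with $\nabla_af\ne0$. Moreover:
\begin{itemize}
\item[(P1)] The law of $(x,a)$ vanishes on all algebraic hypersurfaces.
\item[(P2)] Fix $q=(x,z)$. As $a$ ranges over any nonempty relatively open subset of $\{a: f_a(x)=z\}$, the slopes $\nabla f_a(x)$ affinely span $\reals^{r-1}$.
\item[(P3)] The probability that $q$ lies in a given cube of side $\rho$ is $O(\rho^\eta)$.
\end{itemize}
\end{lemma}
%---------------------------------
\begin{proof}
Localize with respect to the two projections of $\Sigma$, and choose Nash coordinates $p\in\reals^{d'}$ and $a$ on their images, where $d'\le d$. Then $\Sigma$ is a submanifold of the
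$(p,a)$-space, of some codimension $c$. If $c=0$, then $\Sigma$ contains a rectangle of positive measure with $\delta=0$, contrary to~(\ref{eq:F}). If $c\ge2$, take $\varphi=p$,
$\Gamma_u=\{p\}$, and let $\Gamma'_v$ be the fiber of $\Sigma$ over $a$. This contradicts Lemma~\ref{lem:two}, with $(e,i,j)=(d',0,d'-c)$.

So $c=1$, and locally $\Sigma$ is given by a Nash equation $F(p,a)=0$. Both projections are submersions, so $\nabla_pF\ne0$ and $\nabla_aF\ne0$. Choose the neighborhood so that the fibers of
$\Sigma$ over the points $p$ are connected. Let $N(p)$ be the linear span of the vectors $\nabla_pF(p,a)$, taken over the fiber of $p$. By analyticity, every nonempty open part of the
fiber gives the same span. Pick a point $(p_0,a_0)$ of the support near which $\dim N(p)$ has a constant value $r$.

Choose $a_1,\ldots,a_r$ in the fiber of $p_0$ so that the vectors $\nabla_pF(p_0,a_i)$ are independent, and choose vectors $\theta_i$ with $\nabla_aF(p_0,a_i)\cdot\theta_i\ne0$. The equations
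\[
F\bigl(p,\;a_i+y_i(p)\,\theta_i\bigr)=0,\qquad y_i(p_0)=0,
\]
define Nash functions $y_1,\ldots,y_r$ near $p_0$. Their gradients lie in $N(p)$ and are independent at $p_0$, so they form a basis of $N(p)$ near $p_0$. Complete $y=(y_1,\ldots,y_r)$ to Nash
coordinates $(y,y')$. Since $\nabla_pF\in N(p)$, we have $\partial F/\partial y'=0$ on $\Sigma$.

After renumbering, $\partial F/\partial y_r\ne0$ at $(p_0,a_0)$. Put $x=(y_1,\ldots,y_{r-1})$ and $z=y_r$, and solve $F=0$ for $z$. The solution does not depend on $y'$, so it has the form $z=f_a(x)$.
Condition on a small box in $(x,y',a)$ around the chosen point. Property (P1) follows from the choice of $\Sigma$. Property (P2) restates the fact that the normals, which are
proportional to $(-\nabla f_a(x),1)$ in the coordinates $y$, span $N(p)$.

For (P3), let $Q$ be a cube of side $\rho$. Let $U$ consist of the points $u$ of our coordinate box with $q\in Q$, and let $V$ consist of those $v$ whose graph meets $Q$. For $u\in U$ and $v\in V$,
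changing the coordinate $z$ of $u$ by $O(\rho)$ moves the pair into $\Sigma$, where the inner product is zero. The coordinate maps are Lipschitz, so $\delta(U,V)=O(\rho)$.
Now~(\ref{eq:F}) gives $\Pr[q\in Q]\le\pi(U\times V)=O(\rho^\eta)$.
\end{proof}

From now on we work with the pair $(q,a)$, and write $\lambda,\lambda'$ for the laws of $q$ and $a$. Neither has atoms. A rectangle in $(q,a)$ pulls back to a rectangle in $(u,v)$, so
Lemma~\ref{lem:marg} applies to such rectangles too. Let
\[
\xi=\nabla f_a(x)\in\reals^{r-1}
\]
be the \emph{slope} of the pair. We call $\pi$ \emph{transversal} if, for almost every $q$, the conditional law of $\xi$ given $q$ vanishes on every affine hyperplane of $\reals^{r-1}$.
For $r=1$ this holds vacuously.

%--------------------------------------------
\subsection{Handling slopes that lie in a hyperplane}

Suppose that $\pi$ is not transversal. By measurable selection there is a Borel assignment $q\mapsto H(q)$ of hyperplanes such that $\xi\in H(q)$ with positive probability.
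Condition on this event. Note that $H$ need not be semi-algebraic, or even continuous.

Consider the map $\varphi(x,a)=(q,\xi)$, which sends a pair to its tangent element. Using (P1), localize so that $\varphi$ is a submersion onto a Nash manifold $Z$, identified with an open subset of $\reals^e$.
The law of $\varphi$ then vanishes on all algebraic hypersurfaces. Since $\nabla_af\ne0$, the map $(x,a)\mapsto q$ is a submersion. Hence each nonempty fiber $Z_q$ of $Z$ over a point $q$ is a manifold of
dimension $e-r\le r-1$.

For fixed $a$, the values of $\varphi$ lie in a set $\Gamma'_a$ of dimension at most $r-1$, parametrized by $x$. For fixed $q$, they lie almost surely in
\[
\Gamma_q=Z_q\cap\{\xi\in H(q)\}.
\]
This set has empty interior in $Z_q$, for otherwise its preimage would violate (P2). Its dimension is therefore at most $e-r-1$, and in particular $e>r$. Both sets have bounded complexity.
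With $i=e-r-1$ and $j=r-1$ we have $e=i+j+2$, which contradicts Lemma~\ref{lem:two}.

%--------------------------------------------
\subsection{Handling the transversal case}

Suppose now that $\pi$ is transversal. Call $r$ slopes \emph{$\gamma$-spread} if
\[
|\det(\xi_2-\xi_1,\ldots,\xi_r-\xi_1)|\ge\gamma
\]
(an empty determinant is $1$). Given a grid of cubes in $\reals^r$, we \emph{draw $r$ copies} as follows. We choose a cube with probability equal to its $\lambda$-measure, and then draw $r$
independent pairs $(q_i,a_i)$ from $\pi$, each conditioned on $q_i$ lying in that cube.

%---------------------------------
\begin{lemma}\label{lem:copies}
For each $c>0$ there is $\gamma>0$ with the following property. For every grid, and every event $E$ of probability at least $c$, with probability at least $(c/4)^r$ all the $r$ copies lie in $E$ and
their slopes are $\gamma$-spread.
\end{lemma}
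%---------------------------------
\begin{proof}
The slopes are bounded. By transversality and compactness, for almost every $q$ we have
\[
\sup_H\ \Pr\bigl[\,\mathrm{dist}(\xi,H)<\gamma_0\mid q\,\bigr]\to0\qquad\text{as }\gamma_0\to0,
\]
where $H$ ranges over all hyperplanes. Choose $\gamma_0$ so that this supremum is at most $c/4$, except for a set of points $q$ of measure at most $c/2$. Remove those points from $E$, and call the remaining event $E'$.

Suppose that $E'$ has conditional probability $\beta$ in the chosen cube, and draw the copies one at a time. The earlier slopes lie in a common hyperplane. So, with probability at least $\beta-c/4$, the next copy
lies in $E'$ and its slope is at distance at least $\gamma_0$ from their affine hull. The mean of $\beta$ is at least $c/2$, and Jensen's inequality, applied to $\max\{\beta-c/4,0\}^r$, gives the claim with
$\gamma=\gamma_0^{r-1}$.
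\end{proof}

Since $\alpha>2d/(d+1)\ge2r/(r+1)$, we can fix $0<\eps<1/2$ such that
\begin{equation}\label{eq:eps}
2r+3\eps-\alpha(r+1-\eps)<0 .
\end{equation}
For a large integer $w$, the letter $Q$ denotes a dyadic cube of side $2^{-w}$ and positive measure, with center $(x_Q,z_Q)$. The letter $Y$ denotes a dyadic subcube of $Q$ of side $4^{-w}$ and positive measure.
With each $Q$ we associate the parameter
\[
k=k(Q)=\lambda(Q)^{-1/r}.
\]
By (P3), $k\to\infty$ uniformly in $Q$ as $w\to\infty$. The notation $o(1)$ refers to this limit.

%------------------------------
\paragraph{Step 1: Choosing the scale.}
Call $Y\subset Q$ \emph{small} if
\begin{equation}\label{eq:small}
\lambda(Y)\le\lambda(Q)^{2(1-\eps)}=\lambda(Q)\,k^{-r+2r\eps}.
\end{equation}
We claim that there is $c_1>0$ such that, for infinitely many $w$, with probability at least $c_1$ the event $E_0$ of Lemma~\ref{lem:marg} occurs and $q$ lies in a small subcube.

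Let $2^{-h(w)}$ be the measure of the dyadic cube of side $2^{-w}$ that contains $q$. By (P3), $h(w)\ge\eta w-O(1)$. There are only $O(2^{rw})$ cubes, so $h(w)\le(r+1)w$ with probability $1-o(1)$.
Choose $J$ with $(1-\eps)^J(r+1)<\eta/2$, and let $w_0$ be large. Suppose that $h(w_0)\le(r+1)w_0$, and that $h(2w)<2(1-\eps)h(w)$ for each of $w=w_0,2w_0,\ldots,2^{J-1}w_0$. Then
$h(2^Jw_0)<\eta2^Jw_0/2$, which is impossible. Hence, with probability at least $1/2$, the event $E_0$ occurs and $q$ lies in a small subcube at one of these $J$ scales. The claim follows with $c_1=1/(2J)$.

%------------------------------
\paragraph{Step 2: The graphs that serve a cube.}
Define
\[
V_Q=\bigl\{a:\ \Pr[q\in Q\mid a]\ge k^{1-r-\eps}\bigr\}.
\]
By Markov's inequality,
\begin{equation}\label{eq:VQ}
\lambda'(V_Q)\le\lambda(Q)\,k^{r-1+\eps}=k^{-1+\eps}.
\end{equation}

%---------------------------------
\begin{lemma}\label{lem:first}
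With probability $1-o(1)$ we have $a\in V_Q$, where $Q$ is the cube that contains $q$.
\end{lemma}
%---------------------------------
\begin{proof}
Otherwise the complementary event $E$ has probability at least some $c>0$ for infinitely many $w$. Take $\gamma$ from Lemma~\ref{lem:copies}, and draw $r$ copies, using the cubes $Q$.

Let $T_Q$ be the set of tuples $(a_1,\ldots,a_r)$ such that $|f_{a_i}(x_Q)-z_Q|\le C_12^{-w}$ for all $i$, and the slopes $\nabla f_{a_i}(x_Q)$ are $(\gamma/2)$-spread. For a suitable constant $C_1$ and large $w$,
copies in $Q$ with $\gamma$-spread slopes give a tuple in $T_Q$.

Each tuple lies in only $O(1)$ sets $T_Q$. Indeed, the map $x\mapsto(f_{a_i}(x)-f_{a_1}(x))_{i\ge2}$ has bounded second derivatives. At each relevant $x_Q$ its value is $O(2^{-w})$ and its Jacobian is at least $\gamma/2$
in absolute value, so it is uniformly bi-Lipschitz on a ball of constant radius around $x_Q$. That ball thus contains $O(1)$ relevant points $x_Q$, and each of them admits $O(1)$ values of $z_Q$.

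The conditional law of $a$, given $q\in Q$, has density $\Pr[q\in Q\mid a]/\lambda(Q)$ with respect to $\lambda'$. Outside $V_Q$ this density is less than $k^{1-\eps}$. So the probability that all the copies lie in $E$ and are
$\gamma$-spread is at most
\[
\sum_Q\lambda(Q)\,k^{r(1-\eps)}\,(\lambda')^{r}(T_Q)=\sum_Qk^{-r\eps}\,(\lambda')^{r}(T_Q)=o(1),
\]
where $(\lambda')^r$ is the product measure. This contradicts Lemma~\ref{lem:copies}.
\end{proof}

%------------------------------
\paragraph{Step 3: Replacing the graphs by hyperplanes.}
Fix $Q$ with $\lambda'(V_Q)>0$; the other cubes may be ignored. For $a\in V_Q$, consider the vector $(f_a(x_Q),\nabla f_a(x_Q))\in\reals^r$. Move it within its grid cube of side $4^{-w}$ to a vector $\ell_a$, by a Borel map chosen so that
the image of $\lambda'|_{V_Q}$ is absolutely continuous. This is possible because $\lambda'$ has no atoms. We identify a vector $(c_0,c)$ with the affine function $c_0+c\cdot(x-x_Q)$.

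By Taylor's formula, $\ell_a$ and $f_a$ differ by $O(4^{-w})$ over $Q$. Let $Y\subset Q$ have center $(x_Y,z_Y)$. If $a\in V_Q$ and the graph of $f_a$ meets $Y$, then, for a suitable constant $C_2$, $\ell_a$ lies in the slab
\[
W_Y=\bigl\{\ell\in\reals^r:\ |\ell(x_Y)-z_Y|\le C_24^{-w}\bigr\}.
\]

Apply polynomial partitioning, with parameter $k$, to the normalized image of $\lambda'|_{V_Q}$. For each of the $O(k^r)$ cells $G$ put $V_G=\{a\in V_Q:\ell_a\in G\}$. These sets partition $V_Q$ up to a null set, and by~(\ref{eq:VQ})
\begin{equation}\label{eq:VG}
\lambda'(V_G)\le k^{-r-1+\eps}.
\end{equation}
Call $G$ \emph{heavy} for $Y$ if $\Pr[a\in V_G\mid q\in Y]\ge k^{1-r-3\eps}$, and \emph{light} for $Y$ otherwise.

%---------------------------------
\begin{lemma}\label{lem:second}
The probability that $q$ lies in a small subcube $Y$, and $a\in V_G$ for a cell $G$ that is light for $Y$, is $o(1)$.
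\end{lemma}
%---------------------------------
\begin{proof}
In this event $G$ meets $W_Y$. Since $G$ is connected, it either meets one of the two hyperplanes that bound $W_Y$, or is contained in $W_Y$. For each $Y$ there are $O(k^{r-1})$ cells of the first kind, so the light ones among them have
conditional probability $O(k^{-3\eps})=o(1)$.

Let $E$ be the part of the event in which $G\subseteq W_Y$. Suppose that it has probability at least $c>0$ for infinitely many $w$. Take $\gamma$ from Lemma~\ref{lem:copies}, and draw $r$ copies, now using the subcubes $Y$.

Fix $Q$ and a tuple $(G_1,\ldots,G_r)$ of its cells. We claim that only $O(1)$ subcubes $Y\subset Q$ admit $\gamma$-spread copies in $E$ with $a_i\in V_{G_i}$ for all $i$. Fix one such subcube, and one such set of copies.
For large $w$ the slopes of $\ell_{a_1},\ldots,\ell_{a_r}$ are $(\gamma/2)$-spread. If $Y'$ is another such subcube, then $\ell_{a_i}\in G_i\subseteq W_{Y'}$ for every $i$. The center of $Y'$ is therefore within $O(4^{-w})$ of each of these
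$r$ fixed hyperplanes, and hence within $O(4^{-w})$ of their common point. This proves the claim.

There are $O(k^{r^2})$ tuples of cells. Using~(\ref{eq:small}) and the definition of a light cell, the probability that all the copies lie in $E$ and are $\gamma$-spread is at most
\[
\sum_QO\bigl(k^{r^2}\bigr)\cdot\lambda(Q)\,k^{-r+2r\eps}\cdot k^{r(1-r-3\eps)}=\sum_Q\lambda(Q)\,O\bigl(k^{-r\eps}\bigr)=o(1).
\]
This contradicts Lemma~\ref{lem:copies}.
\end{proof}

%------------------------------
\paragraph{Wrapping up.}
For each cell $G$ of $Q$, let $U_G$ be the union of the subcubes $Y\subset Q$ for which $G$ is heavy. By Step~1 and Lemmas~\ref{lem:first} and~\ref{lem:second}, for infinitely many $w$ the rectangles $U_G\times V_G$ cover a part of $E_0$
of probability at least $c_1-o(1)$.

A subcube has at most $k^{r-1+3\eps}$ heavy cells, so
\[
\sum_G\lambda(U_G)\le\lambda(Q)\,k^{r-1+3\eps}=k^{-1+3\eps}.
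\]
Split each $U_G$ into as few parts as possible of measure at most $k^{-r-1}$. For the cube $Q$ this produces
\[
O\bigl(k^r+k^{r+3\eps}\bigr)=\lambda(Q)\cdot O\bigl(k^{2r+3\eps}\bigr)
\]
rectangles. By~(\ref{eq:VG}), both sides of each of them have measure at most $k^{-r-1+\eps}$. Lemma~\ref{lem:marg} and~(\ref{eq:eps}) now give
\[
c_1-o(1)\le\sum_Q\lambda(Q)\,O\bigl(k^{2r+3\eps-\alpha(r+1-\eps)}\bigr)=o(1).
\]
This contradiction completes the proof of Theorem~\ref{thm:rect}, and with it that of Theorem~\ref{thm:main}. $\Box$

%-------------------------------------------
\section{Trading Storage for Query Time}
\label{sec:trade}

For both parts of Theorem~\ref{thm:tradeoff} we stop a known recursive structure at subproblems of size at most $n_0$, and apply Theorem~\ref{thm:main} there.

\paragraph{The range $n\le s\le n^{\alpha_0}$.}
We use the multilevel partition of Matou\v{s}ek and Pat\'akov\'a~\cite{MP}. For a constant $r_0$, it splits a set of $N$ points, in $O(N)$ time, into $O(1)$ exceptional points and $d$ families of $O(1)$ subsets each.
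The subsets of the $i$th family have size at most $N/r_i$, for some constant $r_i\ge r_0$, and each is enclosed in a semi-algebraic cell of constant complexity. A range crosses $O(r_i^{1-1/d})$ of the cells of that family,
with a constant independent of $r_0$.

For large $r_0$, the sum of the $(1-1/d+\eps)$th powers of the sizes of the crossed subsets is at most $\frac12N^{1-1/d+\eps}$. We recurse down to size $n_0$, and store the set of each node as a canonical set. A query then visits
$O^*((n/n_0)^{1-1/d})$ nodes. The sets at the leaves are disjoint, so the storage and preprocessing are $O^*(n\,n_0^{\alpha_0-1})$. Choose $n_0$ so that $n_0^{\alpha_0-1}=s/n$. Since $\alpha_0-1=\frac{d-1}{d+1}$, the query time is
\[
O^*\Bigl((n/n_0)^{1-1/d}\,n_0^{\alpha_0-1}\Bigr)=O^*\Bigl(n^{1-1/d}\,n_0^{-(\alpha_0-1)/d}\Bigr)=O^*\bigl(n/s^{1/d}\bigr).
\]

\paragraph{The range $n^{\alpha_0}\le s\le n^t$.}
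A query is now a point of $\reals^t$, and each input point defines $b$ algebraic surfaces in that space. We use the partition of Agarwal et al.~\cite[Corollary~4.8]{AAEZ}, as Ezra and Sharir do in~\cite{ES}. Given $N$ surfaces, it divides $\reals^t$,
in $O(N)$ expected time, into families $\Omega_0,\ldots,\Omega_t$ of $O(1)$ connected cells of constant complexity, so that each cell of $\Omega_i$ is crossed by at most $N/(4|\Omega_i|^{1/t-\eps})$ surfaces.

With $t'=(1/t-\eps)^{-1}$, the $t'$th powers of these numbers sum to at most $(t+1)4^{-t}N^{t'}\le\frac12N^{t'}$. We recurse on the crossing surfaces, down to size $n_0$, which creates $O^*((n/n_0)^t)$ nodes. A point leaves the recursion at the first
cell at which none of its surfaces remains. It joins the canonical set of that cell if it belongs to the ranges of the cell. A query follows a single path. The storage is $O^*((n/n_0)^tn_0^{\alpha_0})$ and the query time is $O^*(n_0^{\alpha_0-1})$.
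Choosing $n_0^{t-\alpha_0}=n^t/s$ completes the proof of Theorem~\ref{thm:tradeoff}. $\Box$

\paragraph{Processing $m\le n$ queries.}
Apply Theorem~\ref{thm:tradeoff}(i) with $s=\max\{n,(mn)^{d/(d+1)}\}\le n^{\alpha_0}$. The total cost is $O^*(s+mn/s^{1/d})=O^*(s)$. Each query returns its points as a disjoint union of canonical sets. Pairing each canonical set with the queries
that return it gives a biclique partition of size $O^*(s)$. If the graph has no $K_{h,h}$, then each biclique has a side with fewer than $h$ vertices, so its number of edges is at most $h$ times its size. This proves Corollary~\ref{cor:batch}. $\Box$

%-------------------------------------------
\section{Intersection Searching and Collision Detection}
\label{sec:app}

A \emph{family of objects with $t$ parameters} is a family of sets $A_y$, $y\in\reals^t$, defined by one fixed first-order formula over the reals with rational coefficients. The height of an object is the largest height of its parameters.

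%---------------------------------
\begin{theorem}\label{thm:inter}
Fix a family of objects with $d$ parameters, and a second family, in the same space, with any constant number of parameters. Given $n$ objects of height at most $B$ from each family, one can detect or count the intersecting pairs formed by one object
of each family in $O^*(n^{2d/(d+1)})$ deterministic time. Reporting them takes additional time linear in their number.
\end{theorem}
%---------------------------------
\begin{proof}
By quantifier elimination, the condition that the objects with parameters $p\in\reals^d$ and $y$ intersect is a fixed Boolean combination of sign conditions on polynomials $g_i(p,y)$ with rational coefficients. For fixed $y$ this is a range in $\reals^d$
of height $B^{O(1)}$. Apply Theorem~\ref{thm:main} to the points $p$, and query with each $y$.
\end{proof}

\paragraph{Flats amid arbitrary objects.}
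Lines have four parameters in $\reals^3$ and six in $\reals^4$, and hyperplanes in $\reals^4$ have four; in each case we use a constant number of coordinate charts. Against $n$ objects from an arbitrary family, Theorem~\ref{thm:inter} therefore gives
$O^*(n^{8/5})$ time for $n$ lines in $\reals^3$ or $n$ hyperplanes in $\reals^4$, and $O^*(n^{12/7})$ time for $n$ lines in $\reals^4$. The exponents obtained from~(\ref{eq:old}) approach $7/4$ and $11/6$, respectively, as the objects become more complex.

\paragraph{Continuous collision detection.}
Consider $n$ translates of a fixed semi-algebraic body in $\reals^3$, each moving at its own constant velocity during a common time interval. Their traces in space-time form a family with six parameters. Let there also be $n$ obstacles, which may rotate and deform,
subject only to their traces coming from one family. Theorem~\ref{thm:inter} detects a collision between a translate and an obstacle, or counts the colliding pairs, in $O^*(n^{12/7})$ time.

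\medskip
\noindent{\bf Remark.}
Two questions remain open. The first is whether Theorem~\ref{thm:main} holds for arbitrary real inputs. In our proof, the bounded precision pays for the factor $\delta^\eta$, which yields (P3) and thereby the scale chosen in Step~1.
The second is whether, in Theorem~\ref{thm:inter}, the number of parameters of the first family can be replaced by the dimension of the space in which the objects lie.

\end{document}
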